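\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}
\title{A Uniform Lehmer Bound for CM Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a polarized $g$-dimensional abelian variety with complex multiplication over a number field $F$ of degree $d$. Suppose that the multiples of $P\in A(F)$ have Zariski closure of dimension $r\geq 1$. We prove that the N\'eron--Tate height of $P$ is at least $c(g,\epsilon)\,d^{-1/r-\epsilon}$. The constant is independent of $A$ and of the polarization, and the exponent $1/r$ is optimal.
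\end{abstract}

\maketitle

\noindent
For a point $P$ on an abelian variety $A$, let $r(P)$ be the dimension of the Zariski closure of $\Z P$. We write $h(A)$ for the stable Faltings height and put $h^+(A)=\max\{1,h(A)\}$. We say that $A$ is \emph{CM} if $\End(A_{\Qb})\otimes\Q$ contains a commutative semisimple algebra of dimension $2\dim A$. A \emph{torsion coset} is a translate of an abelian subvariety of $A_{\Qb}$ by a torsion point.

\section{Introduction}

\noindent
We prove a lower bound for canonical heights that holds on all CM abelian varieties of a given dimension at once.

\begin{thm}\label{MAIN}
For every $g\geq 1$ and $\epsilon>0$ there is $c(g,\epsilon)>0$ with the following property. Let $F$ be a number field of degree $d$, let $A_{/F}$ be a CM abelian variety of dimension $g$, and let $L$ be a symmetric ample line bundle on $A$. Then every $P\in A(F)$ of infinite order satisfies
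\[ \hh_L(P)\geq c(g,\epsilon)\,\frac{h^+(A)}{d^{\,1/r(P)+\epsilon}}. \]
\end{thm}

\noindent
The abelian Lehmer conjecture predicts the factor $d^{-1/r(P)}$ when $A$ is fixed. The Lang--Silverman conjecture predicts the factor $h^+(A)$ when $F$ is fixed and $r(P)=g$. Theorem \ref{MAIN} proves their common strengthening in the CM case, up to $d^{\epsilon}$. The closest earlier result treats one abelian variety at a time.

\begin{thm}[Laurent \cite{La} for $g=1$, David--Hindry \cite{DH}]\label{DHTHM}
Let $A$ be a CM abelian variety of dimension $g$ over a number field $F$, with a symmetric ample line bundle $L$. There are $c(A_{/F},L)>0$ and $\kappa(g)>0$ such that every point $P$ of degree $D$ over $F$ with $r(P)=g$ satisfies
\[ \hh_L(P)\geq c(A_{/F},L)\,D^{-1/g}(\log 3D)^{-\kappa(g)}. \]
\end{thm}

\noindent
Winckler \cite{Wi} made the constant explicit for $g=1$, and Carrizosa \cite{Ca} replaced $D$ by the degree over the torsion field. In both papers the constant depends on $A$. The uniform bounds known to us have larger exponents. For instance, the following one covers all CM elliptic curves.

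\begin{thm}[Hindry--Silverman \cite{HS}]\label{HSTHM}
There is an absolute $c>0$ such that if $E$ is an elliptic curve with integral $j$-invariant over a number field $F$ of degree $d\geq 2$, then $\hh(P)\geq c\,d^{-3}(\log d)^{-2}$ for all $P\in E(F)$ of infinite order.
\end{thm}

\noindent
For arbitrary abelian varieties, Gaudron and R\'emond \cite{GR} give bounds explicit in $d$ and $h(A)$, in which the exponent of $d$ grows with $g$.

For CM elliptic curves, Theorem \ref{MAIN} lowers the exponent in Theorem \ref{HSTHM} from $3$ to $1+\epsilon$. In every dimension its exponent is the true one. Indeed, for $1\le r\le g$ let $m_{g,r}(d)$ be the infimum of $\hh_L(P)$ over all $F,A,L,P$ as in Theorem \ref{MAIN} with $[F:\Q]\le d$ and $r(P)=r$. Fix a CM elliptic curve $E$ and a point $P_0\in E^r(\Qb)\subset E^g(\Qb)$ with $r(P_0)=r$. A solution of $nP=P_0$ in $E^r$ has degree $O(n^{2r})$ and height $\hh(P_0)/n^2$. Together with Theorem \ref{MAIN}, this gives
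\[ \lim_{d\to\infty}\frac{\log m_{g,r}(d)}{\log d}=-\frac1r. \]

We do not remove the $\epsilon$, and we do not treat degrees over the torsion field. The constant $c(g,\epsilon)$ is ineffective, only because of Lemma \ref{HEIGHT}. Inequality \eqref{REFINED} is an effective version involving the Faltings height and a discriminant.

The proof uses Dobrowolski's Frobenius congruence \cite{Do}, as extended to higher dimension by Amoroso--David \cite{AD} and David--Hindry \cite{DH}. The idea of comparing Hilbert functions by means of the bounds of Chardin and Chardin--Philippon is due to Amoroso and Viada \cite{AV1,AV2}. We make this comparison with Bost's slope method \cite{Bo1}, which keeps the dependence on $h(A)$ polynomial. A pigeonhole argument in \S\ref{SMALL} then takes the place of the descent in \cite{AD,DH}. Finally, the dependence on $A$ is absorbed by the degree of its field of moduli. Clark and Pollack \cite{CP} used the class number for the same purpose in bounding torsion; here the input is Tsimerman's work \cite{Ts}.

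\section{Proof of the Main Theorem}

\noindent
Implied constants, and the constants $c_1,c_2,\dots$, depend only on $g$ unless a subscript indicates further dependence. Until \S\ref{FINAL}, $(A,\lambda)$ is a \emph{principally} polarized CM abelian variety of dimension $g$ over $\Qb\subset\mathbb{C}$.

\subsection{Fields of Moduli and Lifts of Frobenius}\label{SETUP}

Let $R$ be the center of $\End A$, and put $\Delta=|\disc R|$. Then $E=R\otimes\Q$ is a product of CM fields $E_i$. Let $K$ be the compositum of their Galois closures, so that $[K:\Q]\le(2g)!$. Call a prime $p$ \emph{good} if $p\nmid6\Delta$. A good prime is unramified in $K$ and satisfies $R\otimes\Z_p=\OO_E\otimes\Z_p$.

Choose a basis $\eta$ of $A[12]$, and let $k$ be the field of moduli of $(A,\lambda,\eta)$ over $K$. The triple has no nontrivial automorphism, so it has a unique model over $k$. From now on $A$ denotes this model. It has potentially good reduction and rational $12$-torsion, so it extends to an abelian scheme $\cA$ over $\OO_k$ \cite{ST}.

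Let $L$ be the pullback of the Poincar\'e bundle by $(1,2\lambda)$. This is a symmetric line bundle on $A$ with polarization $4\lambda$. It embeds $A$ as a projectively normal subvariety of $\PP^{M-1}_k$, where $M=4^g$. Degrees of subvarieties and the N\'eron--Tate height $\hh$ are taken with respect to $L$.

\begin{lemma}\label{HEIGHT}
For every $\epsilon>0$ we have $h^+(A)+\log\Delta\ll_{\epsilon}[k:\Q]^{\epsilon}$.
\end{lemma}

\begin{proof}
We use two results of Tsimerman \cite[\S\S3--5]{Ts}, which rest on the averaged Colmez formula \cite{AGHM,YZ}. First, the field of moduli of $(A,\lambda)$ has degree $\gg\Delta^{c_1}$ for some $c_1>0$. Second, a simple CM abelian variety of dimension at most $g$, whose endomorphism ring is the maximal order of a field $E'$, has Faltings height at most $O_\epsilon(|\disc E'|^{\epsilon})$.

Let $\Gamma=H_1(A,\Z)$. Since $[\OO_E:R]\le\Delta^{1/2}$, the lattice $\OO_E\Gamma$ defines an isogeny $A\to A'$ over $\Qb$ of degree at most $\Delta^g$. This lattice is a direct sum of fractional ideals of the $E_i$, and the complex structure is given by an element of $E\otimes\R$. So $A'$ is a product of simple abelian varieties with endomorphism rings among the $\OO_{E_i}$. As $|\disc E_i|\le\Delta$, we get $h(A)\le h(A')+\frac g2\log\Delta\le O_\epsilon(\Delta^{\epsilon})$. Now use $\Delta^{c_1}\ll[k:\Q]$.
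\end{proof}

\noindent
For each good prime $p$, fix a prime $\pp$ of $K$ above $p$, and let $q=q_p$ be its norm.

\begin{lemma}\label{FROB}
The extension $k/K$ is abelian and unramified at $\pp$. Let $\sigma\in\Gal(k/K)$ be the Frobenius element of $\pp$. There are an extension $\tau$ of $\sigma$ to $\Qb$ and a $k$-isogeny $\alpha\colon A\to A^{\sigma}$ such that:
\begin{enumerate}
\item[(i)] $\alpha(x)=\tau(x)$ for every torsion point $x$ of order prime to $p$;
\item[(ii)] $\alpha^*L^{\sigma}\cong L^{q}$, and so $\deg\alpha=q^g$;
\item[(iii)] at every prime of $k$ above $\pp$, the isogeny $\alpha$ reduces to the $q$-power Frobenius.
\end{enumerate}
\end{lemma}

\begin{proof}
The reflex norm is a homomorphism of tori $\mathrm{N}\colon K^\times\to E^\times$ whose components are products of conjugates. The main theorem of complex multiplication \cite{Mi} says the following. If $\tau\in\Gal(\Qb/K)$ restricts on $K^{\ab}$ to the arithmetic Artin symbol of a finite id\`ele $s$, then there is a quasi-isogeny $\alpha\colon A\to A^{\tau}$ with $\alpha(x)=\tau(\mathrm{N}(s)x)$ on the adelic Tate module.

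Take $s\in\OO_{K,\pp}\setminus\{0\}$, viewed as an id\`ele with all other components $1$, and let $e$ be its valuation. Then $\mathrm{N}(s)$ is $1$ away from $p$ and lies in $R\otimes\Z_p$ at $p$. So $\alpha$ is an isogeny satisfying (i). Since $\tau$ raises roots of unity of order prime to $p$ to the power $q^e$, the Weil pairing gives $\alpha^*\lambda^{\tau}=q^e\lambda$.

If $e=0$, then $\alpha$ is an isomorphism from $(A,\lambda,\eta)$ to its conjugate, so $\tau$ fixes $k$. Hence $k/K$ is abelian and unramified at $\pp$. If $s=1$, then $\alpha$ is an automorphism of the triple, so $\alpha=1$ and $\tau$ fixes all torsion points. These are therefore rational over $K^{\ab}$.

Now take $e=1$. Then $\tau$ extends $\sigma$, and (i) holds. Since $\Gal(K^{\ab}/K)$ is abelian, every conjugate of $\alpha$ over $k$ also satisfies (i). So $\alpha$ is defined over $k$, and (ii) follows from the definition of $L$. Finally, $\tau$ induces the $q$-power map on the residue field of each prime of $K^{\ab}$ above $\pp$. Thus the two homomorphisms in (iii) agree on all torsion points of order prime to $p$, and so are equal.
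\end{proof}

\noindent
Let $\Phi_p\colon A\to A$ be $\alpha$ followed by the canonical isomorphism of schemes $A^\sigma\to A$. This is a finite \'etale surjection, in general only semilinear over $k$, and $\Phi_p^*L\cong L^q$. If $X$ is a closed point of $A$, then the geometric points of $\Phi_pX$ are the points $\tau^{-1}(\alpha(P))$, where $P$ runs over the geometric points of $X$. In particular
\begin{equation}\label{SCALE}
\hh(\Phi_pX)=q\,\hh(X).
\end{equation}
If $U\subset A$ is a closed subvariety of pure dimension $\delta$, then $\Phi_p^{-1}U$ has pure dimension $\delta$, and the projection formula gives
\begin{equation}\label{PREIMAGE}
\deg\Phi_p^{-1}U=q^{\,g-\delta}\deg U.
\end{equation}

\subsection{Degrees of Frobenius Images}

The next lemma is a variant of the lemmas on exceptional primes in \cite{Do,AD,DH}.

\begin{lemma}\label{DEGREE}
Let $V\subset A$ be a closed subvariety, irreducible over $k$, whose geometric components are not torsion cosets.
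\begin{enumerate}
\item[(i)] The varieties $\Phi_pV$, for $p$ good, are pairwise distinct.
\item[(ii)] We have $\deg\Phi_pV\geq\deg V$ for all but $O(\log(2\deg V))$ good primes $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\mu^{\mathrm{ess}}(V)<\infty$ be the infimum of those $\theta$ for which the points of height at most $\theta$ are Zariski dense in $V$. It is positive by Zhang's theorem on the Bogomolov conjecture \cite{Zh}. By \eqref{SCALE} we have $\mu^{\mathrm{ess}}(\Phi_pV)=q_p\,\mu^{\mathrm{ess}}(V)$, and these numbers are distinct.

(ii) Let $V_1,\dots,V_s$ be the geometric components of $V$, and let $\delta$ be their dimension. Let $G$ be the stabilizer of $V_1$ and $G^0$ its identity component. Each translate of $V_1$ has degree $\deg V_1$, so it is cut out by forms of degree at most $\deg V$. The same is then true of $G=\bigcap_{x\in V_1}(V_1-x)$. By B\'ezout's inequality, $[G:G^0]\le(\deg V)^M$. We discard the primes dividing this index.

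Call $p$ \emph{merging} if $V_j=V_1+t_p$ for some $j\neq1$ and some $t_p\in A[p^\infty]$. For $m\geq1$, call two components $m$-equivalent if they differ by a translation in $A[m^\infty]$. This relation is Galois invariant, so its classes all have the same size $s_m$. Suppose that $p\nmid m$ is merging. Then $V_1+t_p$ is not $m$-equivalent to $V_1$. For otherwise $t_p-t\in G$ for some $t\in A[m^\infty]$; as $t_p$ is a multiple of $t_p-t$, we would have $t_p\in G$. Therefore $s_{mp}\geq2s_m$. It follows that there are at most $\log_2s\le\log_2\deg V$ merging primes. We discard these too.

Let $p$ be one of the remaining good primes. Since $\ker\alpha$ is a $p$-group and Galois permutes the $V_i$ transitively, the varieties $\alpha(V_i)$ are distinct. Also $G\cap\ker\alpha=G^0\cap\ker\alpha$. By Lemma \ref{FROB}(i) we have $\alpha(G^0)=\tau(G^0)$, which has the same degree as $G^0$. So the projection formula gives $\#(G^0\cap\ker\alpha)=q^{\dim G^0}\le q^{\delta}$, and then
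\[ \deg\alpha(V_1)=\frac{q^{\delta}\deg V_1}{\#(G\cap\ker\alpha)}\geq\deg V_1. \]
Summing over the conjugates of $V_1$ proves (ii).
\end{proof}

\subsection{Hilbert Functions of Frobenius Images}

For a reduced closed subscheme $V\subset A$, let $H(V,N)$ be the codimension in $H^0(A,L^N)$ of the space of sections vanishing on $V$. By projective normality this is the usual Hilbert function of $V\subset\PP^{M-1}$. We show that the Frobenius images of a small point, however many we take, impose not many more conditions than the point itself.

\begin{thm}\label{GROWTH}
Let $X$ be a closed point of $A$, let $\cP$ be a nonempty finite set of good primes, and put $S=\bigcup_{p\in\cP}\Phi_pX$. Let $N\geq1$ satisfy $Nq_p\hh(X)\le1$ for all $p\in\cP$. Then
\[ H(S,N)\ll\bigl(h^+(A)+\log N\bigr)^{M+1}H(X,N). \]
\end{thm}

\noindent
Let $\cL$ be the extension of $L$ to $\cA$ that is trivialized along the zero section. It defines norms at the finite places.

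\begin{lemma}\label{CONG}
Suppose that $s\in H^0(\cA,\cL^N)$ vanishes to order at least $T$ at $X$. Then $\|s(y)\|_w\le|p|_w^T$ for every geometric point $y$ of $\Phi_pX$ and every place $w$ of $\Qb$ above $\pp$.
\end{lemma}

\begin{proof}
Write $y=\tau^{-1}(\alpha(P))$, where $P$ is a geometric point of $X$. Since $\tau$ permutes the places above $\pp$, it is enough to prove that $\|s^{\sigma}(\alpha(P))\|_w\le|p|_w^T$ for all $w\mid\pp$.

Embed $\Qb$ in $\mathbb{C}_p$ using $w$. Let $W\subset\mathbb{C}_p$ be the ring of Witt vectors of $\overline{\mathbb{F}}_p$, and let $\varphi$ be its automorphism lifting the $q$-power map. Then $\OO_k\subset W$, and $\varphi$ extends $\sigma$. The ring of integers $O$ of $W[1/p](P)$ equals $W[\varpi]$, where $\varpi$ is a root of an Eisenstein polynomial $u\in W[x]$.

Choose formal coordinates $t=(t_1,\dots,t_g)$ on $\cA_W$, and a trivialization of $\cL$, at the reduction of $P$. Use their $\varphi$-conjugates on $\cA^{\sigma}_W$. Then $s$ and $s^\sigma$ become power series $f$ and $f^{\varphi}$ in $W[[t]]$. Write $t(P)=\gamma(\varpi)$ with $\gamma\in(xW[x])^g$. By Lemma \ref{FROB}(iii),
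\begin{equation}\label{COORD}
t(\alpha(P))\equiv\gamma(\varpi)^q\equiv\gamma^{\varphi}(\varpi^q)\pmod{pO},
\end{equation}
where the power is taken coordinatewise.

For a multi-index $i$, put $f_i=\partial^if/i!\in W[[t]]$, and suppose that $|i|<T$. For every root $\varpi'$ of $u$, the point with coordinates $\gamma(\varpi')$ is a conjugate of $P$ over $k$. So $f_i(\gamma(x))$ vanishes to order at least $T-|i|$ at every root of $u$. By Weierstrass division it is divisible by $u^{T-|i|}$ in $W[[x]]$. Apply $\varphi$ to the coefficients and substitute $x=\varpi^q$. Since $u^{\varphi}(\varpi^q)\equiv u(\varpi)^q=0\pmod{pO}$, we obtain
\[ f_i^{\varphi}\bigl(\gamma^{\varphi}(\varpi^q)\bigr)\in p^{T-|i|}O. \]
Taylor's formula and \eqref{COORD} now give $f^{\varphi}(t(\alpha(P)))\in p^TO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{GROWTH}]
Put $b=h^+(A)+\log N$. We work over a finite extension $k'$ of $k$ over which all geometric points of $X$ and $S$ are rational. Arakelov degrees, slopes $\hat\mu$ and sums over places are normalized by dividing by $[k':\Q]$.

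\smallskip\noindent\textbf{Step 1}: We recall the slope estimates. At each infinite place, give $\cL$ the metric with translation-invariant curvature for which the trivialization at zero is an isometry. Let $\cE$ be $H^0(\cA,\cL^N)\otimes\OO_{k'}$, with the $L^2$ norms for the Haar probability measures. Let $\Omega$ be the cotangent space of $\cA$ along the zero section, with the norms defined by the Riemann forms of $L$. For $w\mid\infty$, let $\rho_w$ be the minimum of $1$ and the length of a shortest nonzero period at $w$. The following facts are known.
\begin{enumerate}
\item[(a)] For $y\in A(k')$, the degree of $y^*\cL$ is $\hh(y)$ \cite[\S4]{Bo1}.
\item[(b)] The bundle $\cE$ is semistable, of slope $-\frac12h(A)+\frac14\log\operatorname{rank}\cE+O(1)$ \cite[\S4]{Bo1}, \cite{Bo2}. So every nonzero quotient bundle has slope at least $-c_2b$.
\item[(c)] We have $\hat\mu_{\max}(\Sym^t\Omega)\le c_3\,t\,h^+(A)$ for $t\geq0$ \cite[\S2 and Appendix]{Gr}.
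\item[(d)] The average of $\rho_w^{-2}$ over $w\mid\infty$ is $O(h^+(A))$. This is the matrix lemma \cite{Au}.
\item[(e)] If $\psi\colon\mathcal{G}_{k'}\to\mathcal{G}'_{k'}$ is an injective linear map between the generic fibers of nonzero hermitian bundles, then $\hat\mu(\mathcal{G})\le\hat\mu_{\max}(\mathcal{G}')+\sum_w\log\|\psi\|_w$ \cite[\S4]{Bo1}.
\end{enumerate}

For $y\in A(k')$ and $t\geq0$, let $j^t_y$ be the map sending a section that vanishes to order at least $t$ at $y$ to its $t$-jet in $\Sym^t\Omega\otimes y^*\cL^N$. It has norm at most $1$ at the finite places, because $\cA$ is smooth. At an infinite place $w$, the open ball of radius $\rho_w/(2\sqrt N)$ about $y$ is embedded. On this ball $\|s\|=|\vartheta(z)|e^{-\pi N|z|^2/2}$ with $\vartheta$ holomorphic, and the exponential factor is at least $e^{-\pi/8}$. The mean value inequality and Cauchy's estimates give $\|j^t_y\|_w\le(c_4\sqrt N/\rho_w)^{t+g}$. So by (d),
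\begin{equation}\label{ARCH}
\sum_{w\mid\infty}\log\|j_y^t\|_w\le c_5(t+1)b.
\end{equation}

\smallskip\noindent\textbf{Step 2}: Let $T\geq1$ be an integer. We filter $\cE$ by taking successive kernels. First, for $t=0,\dots,T-1$ in turn, we take the kernels of the maps $j^t_P$, one geometric point $P$ of $X$ at a time. This leads to the subbundle $\cE'$ of sections vanishing to order at least $T$ at $X$, which is defined over $\OO_k$. Then we take the kernels of the maps $j^0_y$, one geometric point $y$ of $S$ at a time. This leads to a subbundle $\cE''\subset\cE'$. Put
\[ H_0=\operatorname{rank}\cE/\cE',\qquad H_1=\operatorname{rank}\cE'/\cE''. \]

Apply (e) to each nonzero graded piece, using (a), (c), \eqref{SCALE}, \eqref{ARCH} and the hypothesis on $\hh(X)$. A piece of the first kind has slope at most $c_6Tb$. For a piece of the second kind, coming from a point of $\Phi_pX$, Lemma \ref{CONG} shows that the places above $\pp$ contribute at most
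\[ -\frac{T\log q_p}{[K:\Q]}\le-\frac{T}{(2g)!}. \]
So, enlarging $c_6$ if necessary, such a piece has slope at most $c_6b-T/(2g)!$. Degrees are additive, and (b) applies to $\cE/\cE''$. Hence
\[ -c_2b\,(H_0+H_1)\le c_6Tb\,H_0+\Bigl(c_6b-\frac{T}{(2g)!}\Bigr)H_1. \]
Take $T=\lceil2(2g)!\,(c_2+c_6)\,b\rceil$. Then $H_1\ll bH_0$. Since the sections in $\cE''$ vanish on $S$,
\[ H(S,N)\le H_0+H_1\ll bH_0. \]

\smallskip\noindent\textbf{Step 3}: Consider the forms of degree $N$ in $M$ variables whose partial derivatives of order less than $T$ all vanish on $X$. They restrict to sections vanishing to order at least $T$ at $X$. There are at most $T^M$ such derivatives. The Hilbert function of $X$ is nondecreasing, so each derivative imposes at most $H(X,N)$ linear conditions. By projective normality, $H_0\le T^MH(X,N)$. Since $T\ll b$, the theorem follows.
\end{proof}

\subsection{Small Points Lie on Torsion Cosets}\label{SMALL}

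We now play Theorem \ref{GROWTH} against Lemma \ref{DEGREE}.

\begin{thm}\label{COSET}
There are effective constants $\kappa$ and $\Lambda_0$, depending only on $g$, with the following property. Let $n\geq1$, let $Y\subset A$ be the common zero set of a subspace of $H^0(A,L^n)$, and let $\Lambda$ be an integer with
\[ \Lambda\geq\max\{\Lambda_0,\ h^+(A),\ \log\Delta,\ \log n\}. \]
Then every $P\in Y(\Qb)$ with $\hh(P)\le1/(n\Lambda^{\kappa})$ lies on a torsion coset contained in $Y_{\Qb}$.
\end{thm}

\begin{lemma}\label{HILBERT}
Let $V\subset A$ be reduced and closed, of pure dimension $\delta$.
\begin{enumerate}
\item[(i)] We have $H(V,N)\ll N^{\delta}\deg V$ for all $N\geq1$.
\item[(ii)] Let $\nu\geq\deg A$. Suppose that $V$ is a union of irreducible components of the common zero set of a subspace of $H^0(A,L^{\nu})$. Then $\deg V\le\nu^M$, and $H(V,N)\gg N^{\delta}\deg V$ for all $N\geq2M\nu$.
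\end{enumerate}
\end{lemma}

\begin{proof}
Chardin \cite{Ch} proved that $H(V,N)\le\binom{N+\delta}{\delta}\deg V$, which gives (i). In (ii), $A$ is cut out by forms of degree at most $\deg A$. So $V$ is a union of components of an intersection of hypersurfaces of degree at most $\nu$ in $\PP^{M-1}$, and B\'ezout's inequality bounds $\deg V$. For such $V$, Chardin and Philippon \cite[Corollaire 3]{ChP} (see also \cite[\S2]{AV1}) proved that
\[ H(V,N)\geq\binom{N-m+\delta}{\delta}\deg V\qquad\text{for }N>m:=(M-1-\delta)(\nu-1). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{COSET}]
Put
\[ J=\Lambda^{M+3},\qquad Q=J^{2(2g)!},\qquad\Theta=Q^{g+2}, \]
and define $\kappa$ by $\Lambda^{\kappa}=Q\,\Theta^{2g+3}$. Thus $\kappa$ depends only on $g$. We take $\Lambda_0$ large in terms of $g$.

Let $\cP$ consist of the $J$ smallest good primes. Only $O(\Lambda)$ primes are not good. So every $p\in\cP$ satisfies $p\le J^2$, and hence $q_p\le Q$. Let $X\subset Y$ be the closed point underlying $P$, and put $S=\bigcup_{p\in\cP}\Phi_pX$. For $N\le n\Theta^{2g+3}$ we have $NQ\hh(X)\le1$ and $h^+(A)+\log N\le3\Lambda$. So Theorem \ref{GROWTH} gives
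\begin{equation}\label{STAR}
H(S,N)\le\Lambda^{M+2}H(X,N)\qquad(1\le N\le n\Theta^{2g+3}).
\end{equation}

\smallskip\noindent\textbf{Step 1}: We choose a subvariety $V$ through $X$. Let $B_N$ be the common zero set of the sections of $L^N$ that vanish on $S$. Then
\[ S\subset B_{N+1}\subset B_N\qquad\text{and}\qquad H(B_N,N)=H(S,N). \]
Let $\delta(N)$ be the largest dimension of a $k$-irreducible component of $B_N$ that meets $S$. This is a nonincreasing function with values in $\{0,\dots,g\}$. So among the $2g+3$ integers $n\Theta,n\Theta^2,\dots,n\Theta^{2g+3}$ there are three consecutive ones $n_1<n_2<n_3$ at which it takes the same value $\delta$. We shall use the following consequence twice:
\begin{equation}\label{COMPONENT}
\parbox{0.8\textwidth}{every irreducible closed subset of $B_{n_1}$ that has dimension $\delta$ and meets $S$ is an irreducible component of $B_{n_1}$.}
\end{equation}

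Let $U$ be a $\delta$-dimensional component of $B_{n_3}$ that meets $S$. By \eqref{COMPONENT}, Lemma \ref{HILBERT}(ii) applies to $U$ with $\nu=n_1$. With \eqref{STAR} it gives
\begin{equation}\label{LOWER}
n_3^{\delta}\deg U\ll H(U,n_3)\le H(S,n_3)\le\Lambda^{M+2}H(X,n_3).
\end{equation}
There is $p_0\in\cP$ with $\Phi_{p_0}X\subset U$. Let $V$ be an irreducible component of $\Phi_{p_0}^{-1}U$ containing $X$. Then $\dim V=\delta$, and by \eqref{PREIMAGE},
\begin{equation}\label{DEGV}
\deg V\le Q^g\deg U\le Q^gn_1^M.
\end{equation}

\smallskip\noindent\textbf{Step 2}: We claim that for $1\le j\le Qn_2$, every section of $L^j$ that vanishes on $X$ vanishes on $V$. Suppose that some section does not. Then $\delta\geq1$, and the section cuts out on $V$ a set of pure dimension $\delta-1$ containing $X$. By \eqref{DEGV} this set has degree at most $Q^{g+1}n_2\deg U$. Lemma \ref{HILBERT}(i) gives
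\[ H(X,n_3)\ll Q^{g+1}n_2\,n_3^{\delta-1}\deg U=Q^{-1}n_3^{\delta}\deg U. \]
Comparing with \eqref{LOWER}, we get $Q\ll\Lambda^{M+2}$. This is false for large $\Lambda$, because $Q\geq\Lambda^{M+3}$. The claim is proved.

Applied to the equations of $Y$, the claim shows that $V\subset Y$. Next let $p\in\cP$, and let $s$ be a section of $L^{n_2}$ vanishing on $S$. Then $\Phi_p^*s$ is a section of $L^{q_pn_2}$ vanishing on $X$, and hence on $V$. Therefore
\[ \Phi_pV\subset B_{n_2}\qquad\text{for all }p\in\cP. \]

\smallskip\noindent\textbf{Step 3}: The geometric components of $V$ are conjugate, so either all or none of them are torsion cosets. Suppose that none is. By \eqref{DEGV} we have $\log(2\deg V)\ll\Lambda$. So by Lemma \ref{DEGREE}, the set $Z=\bigcup_{p\in\cP}\Phi_pV$ has degree at least $\frac12J\deg V$. Each $\Phi_pV$ contains $\Phi_pX$, so by \eqref{COMPONENT} it is a component of $B_{n_1}$. Since $X\subset V$ and $Z\subset B_{n_2}$, the two parts of Lemma \ref{HILBERT} and \eqref{STAR} give
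\[ J\,n_2^{\delta}\deg V\ll H(Z,n_2)\le H(S,n_2)\le\Lambda^{M+2}H(X,n_2)\ll\Lambda^{M+2}\,n_2^{\delta}\deg V. \]
This is false for large $\Lambda$, because $J=\Lambda^{M+3}$. So the geometric components of $V$ are torsion cosets. They lie in $Y_{\Qb}$, and one of them contains $P$.
\end{proof}

\subsection{Proof of Theorem \ref{MAIN}}\label{FINAL}

We first keep the notation of \S\ref{SETUP}. Let $P\in A(\Qb)$ have $r=r(P)\geq1$ and degree $D$ over $k$, and let $X$ be the underlying closed point. Let $n$ be the least positive integer with $\binom{n+r}{r}>D$, so that $n\ll D^{1/r}$. Let $Y$ be the common zero set of the sections of $L^n$ vanishing on $X$. Then
\[ H(Y,n)=H(X,n)\le D<\binom{n+r}{r}, \]
so $\dim Y<r$ by Noether normalization. But a torsion coset containing $P$ has dimension at least $r$. So no torsion coset in $Y_{\Qb}$ contains $P$, and Theorem \ref{COSET} gives
\begin{equation}\label{REFINED}
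\hh(P)\gg D^{-1/r}\bigl(h^+(A)+\log\Delta+\log D\bigr)^{-\kappa},
\end{equation}
with effective constants depending only on the dimension.

Now let $F,A,L,P$ be as in Theorem \ref{MAIN}, and put $r=r(P)$. By Zarhin's trick \cite{Za}, the CM abelian variety $A_1=(A\times A^{\vee})^4$ has a principal polarization $\lambda$ over $F$, together with an $F$-isogeny $\psi\colon A^8\to A_1$ under which $\lambda$ pulls back to the product polarization defined by $L$. Apply \S\ref{SETUP} to $(A_1,\lambda)$, in dimension $8g$, to obtain $K$, $k$, $\Delta$ and $\hh$. The point $P_1=\psi(P,0,\dots,0)$ satisfies
\[ r(P_1)=r\qquad\text{and}\qquad\hh(P_1)=4\hh_L(P). \]

The field $F'=K\cdot F(A_1[12])$ contains $k$ and has degree $O(d)$. Since the triple $(A_1,\lambda,\eta)$ has no nontrivial automorphism, it is isomorphic over $F'$ to its model over $k$. So both $[k:\Q]$ and the degree $D$ of $P_1$ over $k$ are $O(d)$. Also $h(A_1)=8h(A)$. By Lemma \ref{HEIGHT}, for every $\epsilon'>0$,
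\[ h^+(A)\le h^+(A_1)+\log\Delta+\log D\ll_{\epsilon'}d^{\,\epsilon'}. \]
Inserting this in \eqref{REFINED} gives
\[ \hh_L(P)\gg_{\epsilon'}h^+(A)\,d^{-1/r-(\kappa+1)\epsilon'}. \]
Taking $\epsilon'=\epsilon/(\kappa+1)$ proves Theorem \ref{MAIN}. \qed

\begin{thebibliography}{AGHM}

\bibitem[AD]{AD} F. Amoroso and S. David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. Reine Angew. Math. 513 (1999).

\bibitem[AV1]{AV1} F. Amoroso and E. Viada, \emph{Small points on subvarieties of a torus}, Duke Math. J. 150 (2009).

\bibitem[AV2]{AV2} F. Amoroso and E. Viada, \emph{Small points on rational subvarieties of tori}, Comment. Math. Helv. 87 (2012).

\bibitem[AGHM]{AGHM} F. Andreatta, E. Goren, B. Howard and K. Madapusi Pera, \emph{Faltings heights of abelian varieties with complex multiplication}, Ann. of Math. 187 (2018).

\bibitem[Au]{Au} P. Autissier, \emph{Un lemme matriciel effectif}, Math. Z. 273 (2013).

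\bibitem[Bo1]{Bo1} J.-B. Bost, \emph{P\'eriodes et isog\'enies des vari\'et\'es ab\'eliennes sur les corps de nombres}, Ast\'erisque 237 (1996).

\bibitem[Bo2]{Bo2} J.-B. Bost, \emph{Intrinsic heights of stable varieties and abelian varieties}, Duke Math. J. 82 (1996).

\bibitem[Ca]{Ca} M. Carrizosa, \emph{Petits points et multiplication complexe}, Int. Math. Res. Not. (2009).

\bibitem[Ch]{Ch} M. Chardin, \emph{Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique}, Bull. Soc. Math. France 117 (1989).

\bibitem[ChP]{ChP} M. Chardin and P. Philippon, \emph{R\'egularit\'e et interpolation}, J. Algebraic Geom. 8 (1999); erratum, ibid. 11 (2002).

\bibitem[CP]{CP} P. L. Clark and P. Pollack, \emph{The truth about torsion in the CM case}, C. R. Math. Acad. Sci. Paris 353 (2015).

\bibitem[DH]{DH} S. David and M. Hindry, \emph{Minoration de la hauteur de N\'eron--Tate sur les vari\'et\'es ab\'eliennes de type C.M.}, J. Reine Angew. Math. 529 (2000).

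\bibitem[Do]{Do} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. 34 (1979).

\bibitem[GR]{GR} \'E. Gaudron and G. R\'emond, \emph{Nombre de petits points sur une vari\'et\'e ab\'elienne}, J. Inst. Math. Jussieu (2025).

\bibitem[Gr]{Gr} P. Graftieaux, \emph{Formal groups and the isogeny theorem}, Duke Math. J. 106 (2001).

\bibitem[HS]{HS} M. Hindry and J. Silverman, \emph{Sur le nombre de points de torsion rationnels sur une courbe elliptique}, C. R. Acad. Sci. Paris 329 (1999).

\bibitem[La]{La} M. Laurent, \emph{Minoration de la hauteur de N\'eron--Tate}, S\'eminaire de th\'eorie des nombres, Paris 1981--82, Progr. Math. 38, Birkh\"auser, 1983.

\bibitem[Mi]{Mi} J. S. Milne, \emph{The fundamental theorem of complex multiplication}, arXiv:0705.3446.

\bibitem[ST]{ST} J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).

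\bibitem[Ts]{Ts} J. Tsimerman, \emph{The Andr\'e--Oort conjecture for $\mathcal{A}_g$}, Ann. of Math. 187 (2018).

\bibitem[Wi]{Wi} B. Winckler, \emph{Probl\`eme de Lehmer sur les courbes elliptiques \`a multiplications complexes}, Acta Arith. 182 (2018).

\bibitem[YZ]{YZ} X. Yuan and S.-W. Zhang, \emph{On the averaged Colmez conjecture}, Ann. of Math. 187 (2018).

\bibitem[Za]{Za} Yu. G. Zarhin, \emph{A finiteness theorem for unpolarized abelian varieties over number fields with prescribed places of bad reduction}, Invent. Math. 79 (1985).

\bibitem[Zh]{Zh} S.-W. Zhang, \emph{Equidistribution of small points on abelian varieties}, Ann. of Math. 147 (1998).

\end{thebibliography}

\end{document}
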